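\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hmargin=1in,vmargin=.85in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\BA}{\bm A}\newcommand{\BB}{\bm B}\newcommand{\BC}{\bm C}
\newcommand{\BD}{\bm D}\newcommand{\BE}{\bm E}\newcommand{\BF}{\bm F}
\newcommand{\BG}{\bm G}\newcommand{\BJ}{\bm J}\newcommand{\BM}{\bm M}
\newcommand{\BN}{\bm N}\newcommand{\BP}{\bm P}\newcommand{\BQ}{\bm Q}
\newcommand{\BR}{\bm R}\newcommand{\BS}{\bm S}\newcommand{\BW}{\bm W}
\newcommand{\BX}{\bm X}\newcommand{\BY}{\bm Y}\newcommand{\BZ}{\bm Z}
\newcommand{\I}{\bm I}\newcommand{\BPi}{\bm\Pi}\newcommand{\BDelta}{\bm\Delta}
\newcommand{\bx}{\bm x}\newcommand{\bu}{\bm u}\newcommand{\bv}{\bm v}
\newcommand{\bone}{\bm 1}\newcommand{\lag}{\langle}\newcommand{\rag}{\rangle}
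\newcommand{\E}{\mathbb E}\renewcommand{\Pr}{\mathbb P}
\newcommand{\cE}{\mathcal E_{\BX}}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\VEC}{vec}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{\bf The SDP Relaxation for Quadratic Assignment\\ Is Exact at Constant Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when the standard semidefinite relaxation (SDR) of the quadratic assignment problem returns the permutation that aligns an $n\times n$ matrix with a noisy copy of itself. We give a deterministic sufficient condition that contains the spectral condition of Ling and does not require an eigenvalue gap. We then verify it for symmetric random matrices with i.i.d.\ entries from any nondegenerate law: with high probability, the SDR is exact for every perturbation, random or adversarial, whose columns have norm at most $c\sqrt n$. For the correlated Gaussian Wigner model, this raises the provable noise level from $\sigma\lesssim 1/(n^4\log n)$ to a constant. That order is optimal, since for $\sigma\ge5$ we show that no permutation solves the SDR. For a dense Erd\H os--R\'enyi graph, the SDR stays exact when an adversary changes a small constant fraction of the edges at every vertex.
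\end{abstract}

\section{Introduction}

Suppose that the rows and columns of a symmetric matrix $\BA$ are relabeled after noise has been added, so that we observe $\BA$ and
\begin{equation}\label{def:model}
\BC=\BPi^\top(\BA+\BDelta)\BPi .
\end{equation}
Can a convex program find the permutation matrix $\BPi$? The least squares estimator is a solution of the quadratic assignment problem (QAP)
\begin{equation}\label{def:qap}
\min_{\BPi\in\mathcal P(n)}\|\BA\BPi-\BPi\BC\|_F^2 ,
\end{equation}
where $\mathcal P(n)$ is the set of permutation matrices. This problem is NP-hard. Its semidefinite relaxation (SDR), which goes back to Zhao, Karisch, Rendl and Wolkowicz~\cite{ZKRW}, is often \emph{exact} in experiments: its unique solution is the hidden permutation, and no rounding is needed. This paper addresses the question
\[
\text{\em How much noise can the SDR tolerate and remain exact?}
\]

Ling~\cite{Ling} proved exactness when $\BDelta$ is small relative to the least eigenvalue gap of $\BA$ and the least overlap of an eigenvector with the all-ones vector. These two quantities had appeared in the work of Aflalo, Bronstein and Kimmel~\cite{ABK}. In the correlated Gaussian Wigner model, where $\BDelta$ is $\sigma$ times an independent copy of a Gaussian matrix $\BA$, the bound obtained in~\cite{Ling} is $\sigma\lesssim1/(n^4\log n)$. The experiments there indicate exactness for $\sigma$ of constant order, and proving this is left as an open problem, along with finding a suitable notion of signal strength. Chen and Soh~\cite{CS} gave other exactness conditions, in the form of linear inequalities. Their perturbation theorem compares the noise with the differences between individual entries of the two matrices, and in the Gaussian model the least such difference is polynomially small.

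More is known about cheaper relaxations followed by rounding. For the relaxation to doubly stochastic matrices, Varma, Waldspurger and Massouli\'e~\cite{VWM} and Massouli\'e, Varma, Vassaux and Waldspurger~\cite{MVVW} showed that the solution is close to $\BPi$ for $\sigma=o(n^{-1/2}/\log^4n)$ and far from it for $\sigma=n^{-1/2+\epsilon}$. The regularized relaxation of Fan, Mao, Wu and Xu~\cite{FMWX} can be rounded to $\BPi$ for $\sigma\lesssim1/\log n$. To our knowledge, no convex relaxation of~\eqref{def:qap} was known to succeed at constant noise, even with rounding.

Constant noise has been reached by algorithms designed for particular random models~\cite{MRT,MWXY,DL}. The algorithm of Ding and Li~\cite{DL} works for every fixed $\sigma$, and~\eqref{def:qap} itself recovers $\BPi$ up to $\sigma^2\approx n/(4\log n)$~\cite{G22,WXY}. These results assume random noise. Adversarial corruption confined to a subset of the vertices is studied in~\cite{AH,Li}; in particular, Li~\cite{Li} gives an efficient algorithm when a principal submatrix of size $n/\mathrm{polylog}(n)$ is corrupted. For worst-case $\BA$, O'Donnell, Wright, Wu and Zhou~\cite{OWWZ} proved Lasserre gaps and conditional hardness for matching nearly isomorphic graphs.

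We show that the exactness threshold of the SDR in the Gaussian model is of constant order. The positive part holds for every nondegenerate entry distribution and for adversarial noise. It rests on a measure of signal strength $\kappa(\BA)$, which is a semidefinite version of the robust asymmetry of graphs studied in~\cite{KSV,OWWZ}. The main work is to prove that $\kappa(\BA)\gtrsim n$ for random $\BA$.

\subsection{Notation}

We write $\I_n$, $\BJ_n$ and $\bone_n$ for the identity matrix, the all-ones matrix and the all-ones vector, and $[n]=\{1,\dots,n\}$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The largest absolute entry is $\|\cdot\|_{\max}$, and the largest Euclidean norm of a column is $\|\cdot\|_{2,\infty}\le\|\cdot\|$. The map $\VEC$ stacks columns. A \emph{pair} is a set $e=\{i,j\}\subset[n]$ with $i\ne j$. For symmetric $\BF$ we put $F_e=F_{ij}$, and $\BE_e$ is the matrix with ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. ``With high probability'' (w.h.p.) means with probability tending to one as $n\to\infty$.

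\subsection{Organization}

Section~\ref{s:main} recalls the SDR, states the results and applies them to several models. Sections~\ref{s:det}, \ref{s:rand} and~\ref{s:fail} prove the three theorems. Two facts about path sums are proved in the Appendix.

\section{Preliminaries and main results}\label{s:main}

After relabeling, we may take $\BPi=\I_n$ in~\eqref{def:model}. Thus $\BC=\BA+\BDelta$, with $\BA$ and $\BDelta$ symmetric. Put
\[
\bx=\VEC(\I_n),\qquad \BM=(\I_n\otimes\BA-\BC\otimes\I_n)^2 .
\]

\subsection{Convex relaxation}

The objective in~\eqref{def:qap} equals $\lag\BM,\BX\rag$ for $\BX=\VEC(\BPi)\VEC(\BPi)^\top$. Viewing $\BX$ as an $n\times n$ array of $n\times n$ blocks $\BX_{ij}$, the SDR is
\begin{equation}\label{def:sdr}
\begin{aligned}
\min\quad&\lag\BM,\BX\rag\\
\text{s.t.}\quad&\BX\succeq0,\quad\BX\ge0,\quad\Tr(\BX_{ij})=\delta_{ij},\quad\lag\BX_{ij},\BJ_n\rag=1\quad(i,j\in[n]),\\
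&\textstyle\sum_i\BX_{ii}=\I_n,\quad\sum_{i,j}\BX_{ij}=\BJ_n .
\end{aligned}
\end{equation}
We call it exact if $\bx\bx^\top$ is its unique minimizer. Let $X_{ij}^{ab}$ be the $(a,b)$ entry of $\BX_{ij}$, which one may regard as the weight with which $(i,j)$ is sent to $(a,b)$. Define $\BD$ by $D_{ia}=X_{ii}^{aa}$.

Program~\eqref{def:sdr} is Relaxation~I of~\cite{Ling}. Relaxation~II also requires that
\begin{equation}\label{def:sdr2}
\begin{bmatrix}\BX&\diag(\BX)\\ \diag(\BX)^\top&1\end{bmatrix}\succeq0\quad\text{and}\quad\BD\text{ is doubly stochastic}.
\end{equation}
These constraints are redundant (Lemma~\ref{lem:feas}; see~\cite{PR} for equivalences of this kind). All our results therefore hold for both relaxations.

\subsection{Main theorems}

For feasible $\BX$ and symmetric $\BF$, define
\[
\cE(\BF)=\sum_{i,j,a,b}X_{ij}^{ab}(F_{ij}-F_{ab})^2,\qquad m(\BX)=n-\Tr(\BD).
\]
We will see that $m(\BX)\ge0$, with equality only for $\BX=\bx\bx^\top$. The signal strength of $\BA$ is
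\begin{equation}\label{def:kappa}
\kappa(\BA)=\inf\left\{\frac{\cE(\BA)}{2m(\BX)}:\ \BX\text{ feasible},\ \BX\ne\bx\bx^\top\right\}.
\end{equation}
If $\BX$ comes from a permutation $\BPi$, then $m(\BX)$ counts the indices that are moved, and the ratio equals $\|\BA\BPi-\BPi\BA\|_F^2/\|\BPi-\I_n\|_F^2$. By a \emph{rounding} of $\BX$ we mean any permutation that sends $i$ to $a$ whenever $D_{ia}>1/2$. One exists because $\BD$ is doubly stochastic.

\begin{theorem}\label{thm:det}
The SDR~\eqref{def:sdr} is exact if
\begin{equation}\label{eq:cond}
4\|\BDelta\|_{2,\infty}^2<\kappa(\BA).
\end{equation}
Moreover, if $\kappa(\BA)>0$, then for every $\BDelta$ each rounding of each minimizer mismatches at most $4\|\BDelta\|_F^2/\kappa(\BA)$ indices. Finally, if $(\lambda_k,\bu_k)$ are the eigenvalues and orthonormal eigenvectors of $\BA$, then
\begin{equation}\label{eq:spec}
\kappa(\BA)\ge\frac1n\min_{k\ne l}\ (\lambda_k-\lambda_l)^2\lag\bu_k,\bone_n\rag^2 .
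\end{equation}
\end{theorem}

This contains the two main theorems of~\cite{Ling} for $n\ge4$. Let $\delta=\min_{k\ne l}|\lambda_k-\lambda_l|$ and $\kappa_0=n^{-1}\delta^2\min_k\lag\bu_k,\bone_n\rag^2>0$. The hypothesis in~\cite{Ling} is
$\|\BDelta\|\|\BA\|+\|\BA\BDelta\|_{\max}\le\kappa_0$.
Since $\kappa_0\le\delta^2/n$ and $(n-1)\delta\le2\|\BA\|$, it implies
\[
4\|\BDelta\|_{2,\infty}^2\le\frac{4\kappa_0^2}{\|\BA\|^2}\le\frac{16}{n(n-1)^2}\,\kappa(\BA).
\]
So~\eqref{eq:cond} allows noise that is larger by a factor of order at least $n^{3/2}$, for every $\BA$. For random matrices, however, \eqref{eq:spec} is very far from the truth. The next theorem is our main result.

\begin{theorem}\label{thm:rand}
Let $\xi$ be a real random variable that is not almost surely constant. There is $c>0$, depending only on its law, with the following property. If $\BA$ is symmetric, with independent copies of $\xi$ above the diagonal and an arbitrary diagonal, then w.h.p.
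\[
\kappa(\BA)\ge cn .
\]
On this event the following hold for all symmetric $\BDelta$, including those that depend on $\BA$.
\begin{enumerate}
\item[(a)] If $\|\BDelta\|_{2,\infty}^2<cn/4$, then the SDR is exact.
\item[(b)] Each rounding of each minimizer mismatches at most $4\|\BDelta\|_F^2/(cn)$ indices.
\end{enumerate}
\end{theorem}

No moment assumption is made. When $\xi$ has finite variance and the diagonal is zero, the columns of $\BA$ have norm of order $\sqrt n$. Part (a) then permits noise of the same order as the signal, and $\BDelta=-\BA$ shows that this order cannot be improved. One might hope for more when the noise is independent of $\BA$, but our last theorem rules this out. A \emph{GOE matrix} is a symmetric matrix with independent entries, $\mathcal N(0,1)$ above the diagonal and $\mathcal N(0,2)$ on it.

\begin{theorem}\label{thm:fail}
Let $\BC=\BA+\sigma\BW$, where $\BA$ and $\BW$ are independent GOE matrices and $\sigma\ge0$ may depend on $n$. There is an absolute constant $\sigma_0>0$ such that:
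\begin{enumerate}
\item[(a)] if $\sigma\le\sigma_0$, then w.h.p.\ the SDR is exact;
\item[(b)] if $\sigma\ge5$, then w.h.p.\ the optimal value of~\eqref{def:sdr} is strictly below that of~\eqref{def:qap}, so that no permutation solves the SDR.
\end{enumerate}
\end{theorem}

\subsection{Examples}

Theorem~\ref{thm:fail} treats one of the three models in~\cite{Ling}. We now discuss the other two, and then random graphs.

\paragraph{Example: diagonal signal.}
Let $\BA=\diag(1,\dots,n)$. By Lemma~\ref{lem:feas}, $\cE(\BA)=\sum_{i,a}D_{ia}(i-a)^2\ge m(\BX)$, so $\kappa(\BA)\ge1/2$. Suppose that $\BDelta$ is diagonal with independent $\mathcal N(0,\sigma^2)$ entries. Then $\|\BDelta\|_{2,\infty}\le\sigma\sqrt{2\log n}$ w.h.p., and~\eqref{eq:cond} holds for $\sigma<1/(4\sqrt{\log n})$. This gains a factor $n^2$ over~\cite{Ling}. It is optimal up to a constant, since for $\sigma\ge1/\sqrt{\log n}$ the diagonal of $\BC$ is w.h.p.\ out of order.

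For Wigner noise with zero diagonal, the bound in~\cite{Ling} is $\sigma\le1/(2n^{5/2})$. In fact no bound is needed. By Lemmas~\ref{lem:feas} and~\ref{lem:energy}, the objective equals a constant minus $2\sum_{i,a}C_{ii}A_{aa}D_{ia}$, so the off-diagonal entries of $\BDelta$ do not affect the minimizers.

\paragraph{Example: dense Erd\H os--R\'enyi graphs.}
Let $\BA$ be the adjacency matrix of $G(n,p)$ with $p\in(0,1)$ fixed, and let $c=c(p)$ be as in Theorem~\ref{thm:rand}. An adversary sees the graph, adds and deletes edges, and relabels the vertices. If fewer than $cn/4$ changes are made at each vertex, then the SDR is exact. This covers correlated Erd\H os--R\'enyi graphs in which each pair disagrees with probability at most $c/5$. If we only know that there are at most $\epsilon n^2$ changes in total, then rounding mismatches at most $8\epsilon n/c$ vertices. That order is optimal, since the adversary can isolate $\lfloor\epsilon n\rfloor$ vertices.

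\medskip
Two questions remain open. Our constants $c$ and $\sigma_0$ are very small, and we do not locate the threshold within $[\sigma_0,5]$. Also, the law of $\xi$ is fixed, so graphs with $p\to0$ are not covered.

\section{Proof of Theorem~\ref{thm:det}}\label{s:det}

We work directly with the primal program. Bounding a commutator from below by $n-\Tr(\BD)$ is also the strategy of~\cite{VWM,MVVW} for doubly stochastic matrices. Throughout, $\BX$ is feasible, $m_i=1-D_{ii}$, and $m=m(\BX)=\sum_im_i$.

\subsection{Structure of the feasible set}

Since $\BX\succeq0$, there is a centered Gaussian $n\times n$ matrix $\BP$ with $X_{ij}^{ab}=\E P_{ai}P_{bj}$. In this section $\E$ refers only to $\BP$. Two of the constraints say that $\E\BP^\top\BP=\E\BP\BP^\top=\I_n$.

\begin{lemma}\label{lem:feas}
The following statements hold.
\begin{enumerate}
\item[(i)] $X_{ij}^{ab}=0$ if exactly one of $i=j$ and $a=b$ holds.
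\item[(ii)] Almost surely $\BP\bone_n=\BP^\top\bone_n=\zeta\bone_n$, where $\E\zeta^2=1$ and $\E\zeta P_{ai}=D_{ia}$.
\item[(iii)] $\sum_bX_{ij}^{ab}=D_{ia}$ for every $j$, and $\sum_jX_{ij}^{ab}=D_{ia}$ for every $b$.
\item[(iv)] The constraints~\eqref{def:sdr2} hold, and $m=0$ only if $\BX=\bx\bx^\top$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\BX\ge0$, $\Tr(\BX_{ij})=\delta_{ij}$ and $\sum_i\BX_{ii}=\I_n$.

The column sums $c_i$ of $\BP$ satisfy $\E c_ic_j=\lag\BX_{ij},\BJ_n\rag=1$. Hence $\E(c_i-c_j)^2=0$, and they all equal one variable $\zeta$ with $\E\zeta^2=1$. In the same way $\sum_{i,j}\BX_{ij}=\BJ_n$ makes the row sums equal, and summing all entries shows that they equal $\zeta$. Both sums in (iii) are therefore $\E\zeta P_{ai}$. Taking $j=i$ in the first and using (i) identifies this number as $D_{ia}$. This proves (ii) and (iii).

By (ii), $\BD$ is doubly stochastic, and the block matrix in~\eqref{def:sdr2} is the covariance of $(\VEC(\BP),\zeta)$. If $m=0$, then $\BD=\I_n$. By (iii) and the symmetry $X_{ij}^{ab}=X_{ji}^{ba}$, we have $X_{ij}^{ab}\le\min(D_{ia},D_{jb})$. So all the weight of $\BX_{ij}$ is at $(a,b)=(i,j)$, that is, $\BX=\bx\bx^\top$.
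\end{proof}

The next lemma gives two expressions for $\cE$. One controls functions applied to the eigenvalues of a matrix, by a standard commutator inequality~\cite{Kit}. The other controls functions applied to its entries.

\begin{lemma}\label{lem:energy}
For symmetric $\BF$ and $\BG$,
\begin{equation}\label{eq:two}
\E\|\BF\BP-\BP\BG\|_F^2=\|\BF\|_F^2+\|\BG\|_F^2-2\lag\BG\otimes\BF,\BX\rag=\sum_{i,j,a,b}X_{ij}^{ab}(G_{ij}-F_{ab})^2 .
\end{equation}
For $(\BF,\BG)=(\BA,\BC)$ this equals $\lag\BM,\BX\rag$. Moreover, $\cE(\BF')\le\Lambda^2\cE(\BF)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\BF'=\varphi(\BF)$ in the spectral sense, where $\varphi$ is $\Lambda$-Lipschitz on the spectrum of $\BF$;
\item[(ii)] $\BF'$ has zero diagonal and $F'_{ij}=\varphi(F_{ij})$ for $i\ne j$, where $\varphi$ is $\Lambda$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand the squares. The first equality uses $\E\BP^\top\BP=\E\BP\BP^\top=\I_n$, and the second uses $\sum_{a,b}X_{ij}^{ab}=\sum_{i,j}X_{ij}^{ab}=1$. Also, $\VEC(\BA\BP-\BP\BC)=(\I_n\otimes\BA-\BC\otimes\I_n)\VEC(\BP)$. If $(\mu_k,\bv_k)$ are the eigenpairs of $\BF$, then
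\[
\|\varphi(\BF)\BP-\BP\varphi(\BF)\|_F^2=\sum_{k,l}(\varphi(\mu_k)-\varphi(\mu_l))^2(\bv_k^\top\BP\bv_l)^2\le\Lambda^2\|\BF\BP-\BP\BF\|_F^2,
\]
which gives (i). Case (ii) holds term by term, by $\BX\ge0$ and Lemma~\ref{lem:feas}(i).
\end{proof}

\subsection{Exactness and stability}

\begin{proof}[\bf Proof of Theorem~\ref{thm:det}]
Let $\BX$ be a minimizer. Since $\lag\BM,\bx\bx^\top\rag=\|\BDelta\|_F^2$, identity~\eqref{eq:two} gives
\[
0\ge\lag\BM,\BX-\bx\bx^\top\rag=\cE(\BA)+2\sum_{i,j,a,b}X_{ij}^{ab}\Delta_{ij}(A_{ij}-A_{ab}).
\]
Terms with $(a,b)=(i,j)$ vanish. By Cauchy--Schwarz, the remaining sum has absolute value at most $(\cE(\BA)T)^{1/2}$, where $T=\sum_{i,j}(1-X_{ij}^{ij})\Delta_{ij}^2$. Hence $\cE(\BA)\le4T$. Lemma~\ref{lem:feas}(iii) gives $1-X_{ij}^{ij}\le m_i+m_j$, and so
\[
2m\,\kappa(\BA)\le\cE(\BA)\le4\min\left\{2m\|\BDelta\|_{2,\infty}^2,\ \|\BDelta\|_F^2\right\}.
\]
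Under~\eqref{eq:cond}, the first bound forces $m=0$. The second gives $m\le2\|\BDelta\|_F^2/\kappa(\BA)$. A mismatched index has $m_i\ge1/2$, so there are at most $2m$ of them.

To prove~\eqref{eq:spec}, we may assume that its right side $\kappa_1$ is positive. Let $\BX$ be any feasible point and put $\BR=\BP-\zeta\I_n$. By Lemmas~\ref{lem:feas} and~\ref{lem:energy},
\[
\BR\bone_n=0,\qquad\E\|\BR\|_F^2=2m,\qquad\E\|\BA\BR-\BR\BA\|_F^2=\cE(\BA).
\]
Write $r_{kl}=\bu_k^\top\BR\bu_l$ and $w_k=\lag\bu_k,\bone_n\rag$. Then $r_{kk}w_k=-\sum_{l\ne k}r_{kl}w_l$, so $r_{kk}^2w_k^2\le(n-w_k^2)\sum_{l\ne k}r_{kl}^2$. Therefore
\[
\sum_lr_{kl}^2\le\frac n{w_k^2}\sum_{l\ne k}r_{kl}^2\le\frac1{\kappa_1}\sum_l(\lambda_k-\lambda_l)^2r_{kl}^2 .
\]
Summing over $k$ and taking expectations gives $2m\kappa_1\le\cE(\BA)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rand}}\label{s:rand}

We first reduce to bounded entries. Clip $\xi$ to an interval so large that the result is not constant, and then center and normalize. This is a Lipschitz map, so by Lemma~\ref{lem:energy}(ii) it suffices to bound $\kappa$ for the transformed matrix. From now on,
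\begin{equation}\label{eq:norm}
\xi\text{ is bounded},\qquad\E\xi=0,\qquad\E\xi^2=1,\qquad A_{ii}=0 .
\end{equation}
The key step is to bound the weight with which both indices are moved,
\[
\nu(\BX)=\sum_{i,j}\ \sum_{a\ne i,\ b\ne j}X_{ij}^{ab}.
\]

\begin{proposition}\label{prop:key}
For every $\eta>0$ there is $K_\eta$, depending only on $\eta$ and the law of $\xi$, such that w.h.p.\ every feasible $\BX$ satisfies
\[
\nu(\BX)\le\eta\,n\,m(\BX)+K_\eta\,\cE(\BA).
\]
\end{proposition}

The idea is to label each pair by the signs of its entries in $d$ polynomials of $\BA$, where $d$ is a large constant. The labels are an analogue for pairs of the vertex signatures in~\cite{MRT}. By Lemma~\ref{lem:energy}, the weight that $\BX$ sends between different labels is essentially controlled by $\cE(\BA)$. The weight between equal labels is bounded by a certificate matrix $\BS$ whose norm, divided by $n$, is exponentially small in $d$. To estimate this norm we make the labels independent of the relevant entries by resampling, which costs only a power of $d$.

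\subsection{Path sums and a norm bound}

For a symmetric matrix $\BA$ and $k\ge1$, let $\BY_k(\BA)$ be the symmetric matrix with zero diagonal and
\[
Y_k(\BA)_{ij}=n^{-(k-1)/2}\sum_{\substack{v_0=i,\,v_1,\dots,v_{k-1},\,v_k=j\\ \text{all distinct}}}A_{v_0v_1}A_{v_1v_2}\cdots A_{v_{k-1}v_k}\qquad(i\ne j).
\]
Define the Chebyshev polynomials by $U_0=1$, $U_1(z)=z$ and $U_{k+1}(z)=zU_k(z)-U_{k-1}(z)$, and put
\[
\BF_k=\sqrt n\,U_k(\BA/\sqrt n),\qquad\text{so that }\BF_1=\BA .
\]
The next two lemmas are versions of known facts about Wigner matrices; compare~\cite{FS} and~\cite{PRS}. The Appendix proves them in the form we need.

\begin{lemma}\label{lem:cheb}
Under~\eqref{eq:norm}, for each fixed $k$, the quantity $n^{-1}\|\BF_k-\BY_k(\BA)\|_F^2$ is bounded in probability.
\end{lemma}

\begin{lemma}\label{lem:clt}
Let $(\BA^{\alpha})_\alpha$ be a finite family of symmetric matrices. Suppose that the vectors $(A^\alpha_e)_\alpha$, indexed by pairs $e$, are i.i.d., bounded and centered, with a law that does not depend on $n$ and with covariance $(\rho_{\alpha\alpha'})$. Then any fixed finite collection of the variables $Y_k(\BA^\alpha)_e$ with $k\ge2$ converges in distribution to a centered Gaussian family with covariances $\delta_{ee'}\delta_{kk'}\rho_{\alpha\alpha'}^k$.
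\end{lemma}

We use the following bound of Bandeira and van Handel~\cite[Corollary 3.12 and Remark 3.13]{BvH}. Let $\BB$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, centered and bounded by $H$. Suppose that each row has at most $N$ entries that are not identically zero. Then $\Pr(\|\BB\|\ge KH(\sqrt N+u))\le n\exp(-u^2)$ for all $u\ge0$. Here and below, $K$ is an absolute constant that may change from line to line. Integrating the tail gives
\begin{equation}\label{eq:bvh}
(\E\|\BB\|^q)^{1/q}\le KH\big(\sqrt N+\sqrt{\log n}\big),\qquad q:=2\lceil\log n\rceil .
\end{equation}

The next lemma combines~\eqref{eq:bvh} with standard symmetrization and decoupling~\cite[Chapter 6]{V18}. It is in the spirit of the bounds for sums of random tensor products in~\cite{Pis}.

\begin{lemma}\label{lem:tensor}
Let $(h_e)$ be independent and centered, with $|h_e|\le H$. Fix sets of pairs $\cU,\cV$ and labels $\ell(e)\in\{\pm1\}^d$. Suppose that for each label, each vertex lies in at most $N$ pairs of $\cV$ with that label. Then
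\[
\BS(\cU,\cV,\ell):=\sum_{\substack{e\in\cU,\ f\in\cV\\ e\ne f,\ \ell(e)=\ell(f)}}h_eh_f\,\BE_e\otimes\BE_f
\]
satisfies $(\E\|\BS(\cU,\cV,\ell)\|^q)^{1/q}\le K2^{d/q}H^2\sqrt n\,(\sqrt N+\sqrt{\log n})$.
\end{lemma}

\begin{proof}
Let $\cT$ contain each pair independently with probability $1/2$. Then
\[
\BS(\cU,\cV,\ell)=4\,\E_{\cT}\,\BS(\cU\cap\cT,\cV\setminus\cT,\ell).
\]
By Minkowski's inequality we may therefore assume that $\cU$ and $\cV$ are disjoint. Put $\BB_y=\sum_{f\in\cV,\,\ell(f)=y}h_f\BE_f$ and $\beta=\max_y\|\BB_y\|$. Since there are $2^d$ labels, \eqref{eq:bvh} gives
\[
(\E\beta^q)^{1/q}\le K2^{d/q}H\big(\sqrt N+\sqrt{\log n}\big).
\]
Given $(h_f)_{f\in\cV}$, the matrix $\BS=\sum_{e\in\cU}h_e\BE_e\otimes\BB_{\ell(e)}$ is a sum of independent centered terms. Symmetrization gives $\E\|\BS\|^q\le2^q\,\E\Tr(\widetilde\BS^q)$, where $\widetilde\BS=\sum_{e\in\cU}\varepsilon_eh_e\BE_e\otimes\BB_{\ell(e)}$ and the $\varepsilon_e$ are independent uniform signs.

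Expand this trace over closed walks of length $q$ in $[n]$. A walk with edges $e_1,\dots,e_q\in\cU$ contributes $\varepsilon_{e_1}\cdots\varepsilon_{e_q}$ times a number of absolute value at most $n(H\beta)^q$. The mean of a product of signs is $0$ or $1$. Hence, with $\bm\Gamma=\sum_e\varepsilon_e\BE_e$ summed over all pairs,
\[
\E_\varepsilon\Tr(\widetilde\BS^q)\le n(H\beta)^q\,\E\Tr(\bm\Gamma^q)\le n^2(H\beta)^q(K\sqrt n)^q ,
\]
where the last step is~\eqref{eq:bvh} again. Take expectations and use that $n^{2/q}$ is bounded.
\end{proof}

\subsection{Construction of a certificate}

Choose $t$ with $\Pr(\xi=t)=0$ and $p:=\Pr(\xi>t)\in(0,1)$. Define
\[
h_e=\begin{cases}1/p,&A_e>t,\\ -1/(1-p),&A_e\le t,\end{cases}\qquad H=\max\left\{\frac1p,\frac1{1-p}\right\}.
\]
The $h_e$ are independent and centered. Also, $h_eh_f\ge1$ if $A_e$ and $A_f$ lie on the same side of $t$.

Fix an integer $d\ge2$, independent of $n$, and put $\theta=d^{-2}$ and $L=d^6$. Independently of $\BA$, assign to each pair an independent uniform \emph{class} in $[L]$, and draw an independent copy $\BA'$ of $\BA$. For $r,s\in[L]$, let $\BA^{rs}$ equal $\BA'$ on the pairs of class $r$ or $s$, and $\BA$ elsewhere. Each $\BA^{rs}$ has the law of $\BA$. Define the labels
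\[
\ell^{rs}(e)=\big(\sign Y_k(\BA^{rs})_e\big)_{k=2}^{d+1}\in\{\pm1\}^d,\qquad\sign0:=1 .
\]
Call a vertex \emph{$(r,s)$-regular} if for each $y\in\{\pm1\}^d$ it lies in at most $2^{1-d}n$ pairs $e$ with $\ell^{rs}(e)=y$. Let $\cU^r$ be the set of pairs of class $r$. Let $\cV^{rs}$ be the set of pairs of class $s$ whose two endpoints are $(r,s)$-regular. The certificate is
\begin{equation}\label{def:S}
\BS=\sum_{r,s\in[L]}\BS(\cU^r,\cV^{rs},\ell^{rs}).
\end{equation}

\begin{lemma}\label{lem:S}
With high probability, $\|\BS\|\le KH^2d^{12}2^{-d/2}n$.
\end{lemma}

\begin{proof}
Fix $r,s$ and condition on the classes and on $\BA^{rs}$. This fixes $\cU^r$, $\cV^{rs}$ and $\ell^{rs}$, while the entries $A_e$ of class $r$ or $s$ remain independent copies of $\xi$. So Lemma~\ref{lem:tensor} applies with $N=2^{1-d}n$. Remove the conditioning and sum over the $L^2=d^{12}$ terms by Minkowski's inequality. For large $n$ this gives $(\E\|\BS\|^q)^{1/q}\le KH^2d^{12}2^{-d/2}n$. By Markov's inequality, twice this bound is exceeded with probability at most $2^{-q}$.
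\end{proof}

Next we show that resampling rarely changes a label. Call a pair $e$ \emph{good} if, for all $2\le k\le d+1$ and all $r,s\in[L]$,
\begin{enumerate}
\item[(G1)] $|A_e-t|>\theta$;
\item[(G2)] $|Y_k(\BA)_e|>2\theta$ and $|Y_k(\BA^{rs})_e-Y_k(\BA)_e|<\theta$;
\item[(G3)] $|(F_k)_e-Y_k(\BA)_e|<\theta$;
\item[(G4)] both endpoints of $e$ are $(r,s)$-regular.
\end{enumerate}
Let $\Omega$ be the set of $(i,j)\in[n]^2$ such that $i\ne j$ and $\{i,j\}$ is not good.

\begin{lemma}\label{lem:bad}
With high probability $|\Omega|\le b_dn^2$, where
\[
b_d=\Pr(|\xi-t|\le d^{-2})+3/d+2d^{13}\exp(-d/16).
\]
In particular, $b_d\to0$ as $d\to\infty$.
\end{lemma}

\begin{proof}
The fraction of pairs violating (G1) tends in probability to $\Pr(|\xi-t|\le\theta)$. The fraction violating (G3) tends to zero by Lemma~\ref{lem:cheb}. For the other two conditions, apply Lemma~\ref{lem:clt} to the family consisting of $\BA$ and all $\BA^{rs}$. Its law is invariant under relabeling the vertices.

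Let $I_e$ indicate that (G2) fails. The boundary of this event has measure zero under the Gaussian limit, and distinct pairs are independent in the limit. Thus $\E I_{\{1,2\}}\to z$ and $\E I_{\{1,2\}}I_{\{3,4\}}\to z^2$, where $z$ is the Gaussian probability of failure. By Chebyshev's inequality, the fraction of pairs violating (G2) tends in probability to $z$. The covariance $\rho$ of $A_e$ and $A^{rs}_e$ is at least $1-2/L$. So the limit of $Y_k(\BA^{rs})_e-Y_k(\BA)_e$ has variance $2(1-\rho^k)\le4(d+1)/L$, while the limit of $Y_k(\BA)_e$ is standard normal. A union bound gives
\[
z\le2d\theta+2dL^2\exp\left(-\frac{\theta^2L}{8(d+1)}\right)\le\frac2d+2d^{13}\exp(-d/16).
\]

Finally, $\ell^{rs}(\{1,2\})$ and $\ell^{rs}(\{1,3\})$ are asymptotically independent and uniform. By Chebyshev's inequality, $n^{-1}|\{j\ne1:\ell^{rs}(\{1,j\})=y\}|\to2^{-d}$ in probability for each $y,r,s$. So a given vertex is w.h.p.\ $(r,s)$-regular for all $r,s$. By Markov's inequality, the fraction of pairs violating (G4) tends to zero in probability. The extra $1/d$ in $b_d$ absorbs the errors.
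\end{proof}

\subsection{The lower bound on the signal strength}

\begin{proof}[\bf Proof of Proposition~\ref{prop:key}]
By~\eqref{eq:bvh}, w.h.p.\ the spectrum of $\BA/\sqrt n$ lies in a fixed compact interval. Let $\Lambda_k$ be the Lipschitz constant of $U_k$ on that interval. We work on this event and on the events of Lemmas~\ref{lem:S} and~\ref{lem:bad}. The rest of the argument is deterministic and applies to every feasible $\BX$. By Lemma~\ref{lem:energy}(i),
\begin{equation}\label{eq:Fk}
\cE(\BF_k)\le\Lambda_k^2\,\cE(\BA).
\end{equation}

Let $\mathcal Q$ be the set of quadruples $(i,j,a,b)$ with $a\ne i$, $b\ne j$, $i\ne j$, $a\ne b$ and $\{i,j\}\ne\{a,b\}$. By Lemma~\ref{lem:feas}(i), the only other terms of $\nu(\BX)$ are $X_{ii}^{aa}=D_{ia}$ with $a\ne i$, and $X_{ij}^{ji}\le D_{ij}$ with $j\ne i$. Hence
\begin{equation}\label{eq:deg}
\nu(\BX)\le2m+\sum_{\mathcal Q}X_{ij}^{ab}.
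\end{equation}

We claim that every quadruple in $\mathcal Q$ satisfies
\begin{equation}\label{eq:point}
1\le S_{ij}^{ab}+(1+H^2)\left[\mathbf 1_{\Omega}(i,j)+\mathbf 1_{\Omega}(a,b)+\theta^{-2}\sum_{k=1}^{d+1}\big((F_k)_{ij}-(F_k)_{ab}\big)^2\right].
\end{equation}
Let $e=\{i,j\}$ and $f=\{a,b\}$ have classes $r$ and $s$. Only the $(r,s)$ term of~\eqref{def:S} contributes to $S_{ij}^{ab}$, which is therefore $h_eh_f$ or $0$. So $S_{ij}^{ab}\ge-H^2$, and~\eqref{eq:point} holds if the bracket is at least one. Otherwise $e$ and $f$ are good, and $|(F_k)_e-(F_k)_f|<\theta$ for $1\le k\le d+1$. Taking $k=1$ and using (G1), we see that $A_e$ and $A_f$ lie on the same side of $t$. For $k\ge2$, (G2) and (G3) show that $|(F_k)_e|>\theta$ and that $(F_k)_e$ has the sign of $Y_k(\BA^{rs})_e$. The same holds for $f$, and so $\ell^{rs}(e)=\ell^{rs}(f)$. By (G4), $f\in\cV^{rs}$. Thus $S_{ij}^{ab}=h_eh_f\ge1$, which proves the claim.

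Multiply~\eqref{eq:point} by $X_{ij}^{ab}\ge0$ and sum over $\mathcal Q$. To bound the first term, let $\BX^\circ$ be $\BX$ with the $n$ rows and columns in the support of $\bx$ set to zero. Then $\BX^\circ\succeq0$ and $\Tr(\BX^\circ)=m$. The entry $S_{ij}^{ab}$ vanishes if $i=j$, $a=b$ or $\{i,j\}=\{a,b\}$, so
\[
\sum_{\mathcal Q}X_{ij}^{ab}S_{ij}^{ab}=\lag\BS,\BX^\circ\rag\le\|\BS\|\,m .
\]
Next, Lemma~\ref{lem:feas}(iii) gives $\sum_{a\ne i,\,b\ne j}X_{ij}^{ab}\le\min(m_i,m_j)\le\sqrt{m_im_j}$ for each $(i,j)$. By Cauchy--Schwarz,
\[
\sum_{\mathcal Q}X_{ij}^{ab}\,\mathbf 1_\Omega(i,j)\le\sum_{(i,j)\in\Omega}\sqrt{m_im_j}\le\sqrt{|\Omega|}\;m\le\sqrt{b_d}\,nm .
\]
The same bound holds for $\mathbf 1_\Omega(a,b)$, because $\sum_{i\ne a,\,j\ne b}X_{ij}^{ab}\le\min(m_a,m_b)$ for each $(a,b)$. Combining these estimates with~\eqref{eq:Fk} and~\eqref{eq:deg}, we obtain
\[
\nu(\BX)\le\left(\frac2n+KH^2d^{12}2^{-d/2}+2(1+H^2)\sqrt{b_d}\right)nm+(1+H^2)\,d^4\sum_{k=1}^{d+1}\Lambda_k^2\;\cE(\BA).
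\]
Choose $d$ so that the expression in parentheses is below $\eta$ for large $n$. The resulting statement involves only $\BA$, so it holds w.h.p.\ without reference to the auxiliary randomness.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:rand}]
Choose $\gamma>0$ with $\Pr(|\xi-\xi'|\ge\gamma)\ge2\gamma$, where $\xi'$ is an independent copy of $\xi$. For $i\ne a$, let
\[
\mathcal G_{ia}=\{j\notin\{i,a\}:|A_{ij}-A_{aj}|\ge\gamma\}.
\]
By Hoeffding's inequality and a union bound, w.h.p.\ $|\mathcal G_{ia}|\ge\gamma n$ for all $i\ne a$. Lemma~\ref{lem:feas}(iii) then gives, for every feasible $\BX$,
\[
\gamma nm\le\sum_{i\ne a}|\mathcal G_{ia}|D_{ia}=\sum_{i\ne a}\sum_{j\in\mathcal G_{ia}}\sum_bX_{ij}^{ab}\le\gamma^{-2}\cE(\BA)+\nu(\BX).
\]
In the last step, the terms with $b=j$ have $(A_{ij}-A_{ab})^2\ge\gamma^2$, and the terms with $b\ne j$ belong to $\nu(\BX)$. Proposition~\ref{prop:key} with $\eta=\gamma/2$ yields
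\[
\kappa(\BA)\ge\frac{\gamma\,n}{4(\gamma^{-2}+K_{\gamma/2})}.
\]
As noted before~\eqref{eq:norm}, this proves $\kappa(\BA)\ge cn$ for general $\xi$. Parts (a) and (b) follow from Theorem~\ref{thm:det}.
\end{proof}

\section{Proof of Theorem~\ref{thm:fail}}\label{s:fail}

Part (a) follows from Theorem~\ref{thm:rand} with $\sigma_0=\sqrt c/3$, since $\|\BW\|_{2,\infty}=(1+o(1))\sqrt n$ w.h.p. For part (b), we tilt the average of all permutations toward the data, as is common in SDP lower bounds such as~\cite{FK03}.

\begin{lemma}\label{lem:clip}
For a GOE matrix $\BA$, there is a symmetric matrix $\BF$ with zero diagonal and $\BF\bone_n=0$ such that w.h.p.
\[
\|\BF\|_{\max}\le2+o(1),\qquad\|\BF\|\le(2+o(1))\sqrt n,\qquad\lag\BA,\BF\rag\ge0.95\,n^2 .
\]
\end{lemma}

\begin{proof}
Let $\psi(z)=\max(-2,\min(z,2))$. Let $\BF^0$ have zero diagonal and off-diagonal entries $\psi(A_{ij})$. These are i.i.d., bounded and centered, with variance at most one. By the F\"uredi--Koml\'os theorem~\cite{FuK}, such a matrix has norm at most $(2+o(1))\sqrt n$ w.h.p. Also, $n^{-2}\lag\BA,\BF^0\rag$ tends in probability to $\E g\psi(g)=\Pr(|g|\le2)>0.954$, where $g$ is standard normal.

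Let $z_i$ be the row sums of $\BF^0$, and put
\[
v_i=\frac1{n-2}\Big(z_i-\frac{\sum_jz_j}{2n-2}\Big),\qquad\BF=\BF^0-\bv\bone_n^\top-\bone_n\bv^\top+2\diag(\bv).
\]
Then $\BF$ has zero diagonal and zero row sums. By Hoeffding's inequality, $\max_i|v_i|=o(1)$ w.h.p. Since $\sum_{i,j}|A_{ij}|=O(n^2)$ w.h.p., the first and third bounds follow. With $\BQ=\I_n-\BJ_n/n$, we have $\BF=\BQ\BF\BQ=\BQ(\BF^0+2\diag(\bv))\BQ$, which gives the second.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:fail}(b)]
Let $\tau=\sqrt{1+\sigma^2}>5$, so that $\BC/\tau$ is a GOE matrix. Let $\BF$ and $\BG$ be given by Lemma~\ref{lem:clip} for $\BA$ and $\BC/\tau$ respectively. Define
\[
\BX_0=\frac{\BJ_n\otimes\BJ_n}{n^2}+\frac{\BQ\otimes\BQ}{n-1},\qquad\BX=\BX_0+\frac{0.99}{4n^2}\,\BG\otimes\BF .
\]
The entry $(X_0)_{ij}^{ab}$ is $1/n$ if $i=j$ and $a=b$, is $1/(n(n-1))$ if $i\ne j$ and $a\ne b$, and is zero otherwise. Thus $\BX_0$ is the average of $\VEC(\BPi)\VEC(\BPi)^\top$ over all permutations, and it is feasible.

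We check that $\BX$ is feasible w.h.p. The linear constraints are preserved because $\BF$ and $\BG$ have zero trace and zero entry sum. The added term vanishes unless $i\ne j$ and $a\ne b$, and its entries have absolute value at most $(0.99+o(1))/n^2$. Hence $\BX\ge0$. It has norm at most $(0.99+o(1))/n$, and its range lies in that of the projection $\BQ\otimes\BQ$. Hence $\BX\succeq0$.

By~\eqref{eq:two}, minimizing $\lag\BM,\cdot\rag$ over the feasible set amounts to maximizing $\lag\BC\otimes\BA,\cdot\rag$. The trace and the off-diagonal entry sum of a GOE matrix have standard deviations $O(\sqrt n)$ and $O(n)$. So $\tau^{-1}\lag\BC\otimes\BA,\BX_0\rag$ is bounded in probability, and w.h.p.
\[
\lag\BC\otimes\BA,\BX\rag\ge\Big(\frac{0.99\cdot0.95^2}4-o(1)\Big)\tau n^2>0.22\,\tau n^2 .
\]
The value of a permutation $\BPi$ is $\lag\BC,\BPi^\top\BA\BPi\rag\le\|\BA\|_F^2+\sigma\lag\BW,\BPi^\top\BA\BPi\rag$. Given $\BA$, the last inner product is centered Gaussian with variance $2\|\BA\|_F^2$. A union bound over the $n!$ permutations shows that w.h.p.
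\[
\max_{\BPi}\lag\BC,\BPi^\top\BA\BPi\rag\le(1+o(1))n^2+O\big(\sigma n^{3/2}\sqrt{\log n}\big)\le(0.2+o(1))\,\tau n^2 .
\]
So $\BX$ is strictly better than every permutation.
\end{proof}

\section*{Appendix}

\begin{proof}[\bf Proof of Lemma~\ref{lem:cheb}]
Put $\BN_0=\I_n$ and $\BN_k=\BY_k(\BA)/\sqrt n$, so that $\BN_1=\BA/\sqrt n$. Distinct paths with given endpoints give orthonormal monomials, so $\E\|\BN_k\|_F^2\le n$. For $k\ge1$,
\[
(\BN_k\BN_1)_{ij}=n^{-(k+1)/2}\sum_{\substack{v_0=i,\,v_1,\dots,v_k\\ \text{all distinct}}}A_{v_0v_1}\cdots A_{v_{k-1}v_k}A_{v_kj}.
\]
The terms with $j\notin\{v_0,\dots,v_k\}$ give $\BN_{k+1}$, and those with $j=v_k$ vanish. If $j=v_{k-1}$, write $A_{jv_k}^2=1+(A_{jv_k}^2-1)$. There are $n-k$ choices of $v_k$, so the constant $1$ contributes $(1-k/n)\BN_{k-1}$. Thus
\[
\BN_k\BN_1=\BN_{k+1}+(1-k/n)\BN_{k-1}+\BZ_k ,
\]
where $\BZ_k$ collects the terms with the factor $A_{jv_k}^2-1$ and the terms with $j\in\{v_0,\dots,v_{k-2}\}$.

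Over all its entries, $\BZ_k$ has at most $kn^{k+1}$ terms. Each is $n^{-(k+1)/2}$ times a product of bounded centered functions of the entries at distinct pairs. Two terms are uncorrelated unless they use the same set of pairs, and each set occurs in $O_k(1)$ terms. Hence $\E\|\BZ_k\|_F^2=O(1)$.

The differences $\BR_k=\BN_k-U_k(\BN_1)$ satisfy $\BR_0=\BR_1=0$ and
\[
\BR_{k+1}=\BR_k\BN_1-\BR_{k-1}+(k/n)\BN_{k-1}-\BZ_k .
\]
By~\eqref{eq:bvh}, $\|\BN_1\|$ is bounded in probability. By induction, so is $\|\BR_k\|_F=n^{-1/2}\|\BY_k(\BA)-\BF_k\|_F$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:clt}]
We use the method of moments. Expand $\E\prod_{u=1}^wY_{k_u}(\BA^{\alpha_u})_{e_u}$ as a sum over $w$-tuples of paths. There are $N=\sum_u(k_u-1)$ interior positions, and the normalizing factor is $n^{-N/2}$. Call a vertex \emph{free} if it belongs to none of the pairs $e_u$.

A tuple has mean zero unless each of its edges lies on at least two of the paths. In that case each free vertex that is used lies on at least two paths, so at most $N/2$ free vertices are used. The entries are bounded, and there are $O(n^j)$ tuples with $j$ free vertices. Hence only tuples with exactly $N/2$ free vertices contribute to the limit. In these, every interior vertex is free and lies on exactly two paths.

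Let $v$ be an interior vertex of a path $\omega$, and let $\omega'$ be the other path through $v$. Both edges of $\omega$ at $v$ lie on a second path, which must be $\omega'$. So the interior neighbors of $v$ on $\omega$ also lie on $\omega'$. Continuing along $\omega$ shows that $\omega\subseteq\omega'$, and by symmetry the two paths coincide. Thus the paths are matched into identical couples, and different couples have disjoint interiors. Since $k_u\ge2$, every edge has an interior endpoint, so different couples share no edge.

A matching of $[w]$ can occur only if $e_u=e_{u'}$ and $k_u=k_{u'}$ for all matched $u,u'$. It then arises from $(1+o(1))n^{N/2}$ tuples, each with mean $\prod_{\{u,u'\}}\rho_{\alpha_u\alpha_{u'}}^{k_u}$. The limiting moment is therefore given by Wick's formula for the stated Gaussian family.
\end{proof}

\end{document}
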